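\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ach}{\mathfrak A}
\newcommand{\bel}{\mathfrak B}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dwc}{dwc}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\val}{val}

\title{Deciding and Approximating\\ Generalized-Reachability Stochastic Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a generalized-reachability stochastic game, one player must reach each of
$n$ targets with a prescribed probability, whatever the opponent does. The
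achievable probability vectors are known to be approximable, but no convergence
rate was known, and decidability has been open. We show that achievability is
decidable if and only if $n\le2$. With two targets, the achievable set of every
game can be computed exactly. With three, the problem is undecidable even for
stopping games. We also give an explicit convergence rate for value iteration
in every dimension, and prove that approximation is EXPTIME-complete for every
$n\ge3$.
\end{abstract}

\section{Introduction}

\para{Stochastic games} (SG) are played on a finite graph by Maximizer,
Minimizer and chance. When Maximizer has a single target to reach, the value is
a computable rational number, and both players have optimal strategies that use
neither memory nor randomization~\cite{Condon}.

\para{Generalized reachability} asks for one strategy of Maximizer that
guarantees $\mathbb P(\Diamond T_i)\ge v_i$ for $n$ targets at once. The vector
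$v$ is then called \emph{achievable}. Such a strategy may need randomization
and infinite memory~\cite{CFKSW}.

Ashok, Chatterjee, K\v{r}et\'insk\'y, Weininger and Winkler~\cite{ACKWW} proved
that the achievable set of any SG can be approximated to any precision. Their
algorithm has no bound on its running time, and they ask for a convergence
rate. They name decidability as the main open question, with two open cases:
stopping games with more than two objectives, and general games with two or
more. The only dimension-restricted case previously settled, beyond $n=1$, is
that of stopping games with two objectives, shown decidable by Brenguier and
Forejt~\cite{BF}. Decidability is still listed as open in~\cite{GLM}.

\para{Our contribution} settles both cases.

\begin{theorem}[Exact problem]\label{thm:exact}\leavevmode
\begin{enumerate}
\item[(a)] For $n\le2$ and every SG, stopping or not, the Pareto frontier is
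piecewise linear with finitely many algebraic vertices. The frontier and the
achievable set can be computed exactly. In particular, achievability is
decidable.
\item[(b)] For every fixed $n\ge3$, achievability is undecidable. For stopping
games it is $\Pi^0_1$-complete.
\end{enumerate}
\end{theorem}

So from dimension three on, one has to approximate. We determine the cost of
doing so. Let $m$ be the number of states plus the number of state-action
pairs, and let $p$ be the least positive transition probability.

\begin{theorem}[Approximate problem]\label{thm:approx}\leavevmode
\begin{enumerate}
\item[(a)] For every SG, every $n$ and $0<\eps\le1$, value iteration from below
has additive error at most $\eps$ in every coordinate after $k\ge K(\eps)$
steps, where
\[
K(\eps)=m\,4^n\left(\frac{8m(n+1)^2}{p^{\,m+1}\eps^2}\right)^{n(m+1)}.
\]
\item[(b)] With $\eps$ given in binary, an $\eps$-approximation of the Pareto
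frontier can be computed in exponential time. The associated gap problem is
EXPTIME-complete for every fixed $n\ge3$, and also when $n$ is part of the
input.
\end{enumerate}
\end{theorem}

The proofs rest on the following ideas.
\begin{itemize}
\item For two objectives we follow an accumulation point of vertices through
the game, as in~\cite{BF}. In place of the stopping assumption, we cut off a
part of the frontier that is justified only by itself. This is related to the
deflating of~\cite{KKKW,ACKWW}. Two further finite tests recognize the least
fixpoint and its achievable boundary points.
\item For the rate we let Minimizer split a weight vector over the objectives,
and pay for errors with the variance of the split. Splitting and variance
bounds come from games with incomplete information~\cite{AM,RV}. We combine
them with a quadratic regularization and a separation of scales.
\item For the lower bounds we show that a third objective lets a game rescale
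two objectives by \emph{different} factors. We then store a machine
configuration as a point on a parabola, where randomization is of no use.
Monniaux~\cite{Mon19,Mon26} uses parabolas in the same way to rule out convex
combinations in polyhedral program invariants.
\end{itemize}

\para{Related work.}
Multi-objective reachability is decidable for Markov decision processes
(MDP)~\cite{EKVY}. For games, Chen et al.~\cite{CFKSW} introduced the
set-valued value iteration used here. They proved PSPACE-hardness, and
undecidability when Maximizer must play \emph{deterministically}. That proof
depends on the restriction, as~\cite{BF} points out, whereas our strategies are
unrestricted. Disjunctions of objectives are treated in~\cite{WW} and
qualitative objectives in~\cite{GLM}.

\para{Structure of the paper.}
Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:example} shows
what goes wrong without the stopping assumption. Section~\ref{sec:algo} gives
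the algorithms and Section~\ref{sec:correct} proves them correct.
Section~\ref{sec:lower} contains the lower bounds, and
Section~\ref{sec:conc} concludes. Two standard lemmas are proved in the
appendix.

\section{Preliminaries}\label{sec:prelim}

\subsection{Stochastic Games and Generalized Reachability}

An SG has a finite set $S$ of states, each owned by Maximizer or Minimizer, and
an initial state $s_0$. Each state has a finite non-empty set of actions, and
each action has a rational distribution over successor states. A strategy maps
histories to distributions over actions. The game is \emph{stopping} if an
absorbing state is reached almost surely under all strategies. Given
$T_1,\dots,T_n\subseteq S$, a vector $v\in\R^n$ is \emph{achievable} if
Maximizer has a strategy $\sigma$ with
$\mathbb P^{\sigma,\tau}(\Diamond T_i)\ge v_i$ for all $i$ and all strategies
$\tau$ of Minimizer.

\subsection{Geometry and Problem Formulation}\label{sec:problem}

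Vectors are ordered componentwise. We write $\one$ for the all-ones vector,
$e_i$ for the unit vectors, $|v|$ for the Euclidean norm, and $v^+$ for the
componentwise maximum of $v$ and $0$. Sums of sets are Minkowski sums. The
downward closure $\dwc Y$ is taken in all of $\R^n$. The \emph{Pareto frontier}
is the non-negative part of the boundary of the achievable set.

\emph{Achievability} asks whether a given rational vector is achievable. An
\emph{$\eps$-approximation} is a downward closed polyhedron $\Lambda$ such that
the achievable set lies between $\Lambda$ and $\Lambda+\eps\one$. In the
\emph{gap problem} we are given $v$ and $\eps>0$, and must distinguish the case
that $v$ is achievable from the case that $v-\eps\one$ is not. All numbers are
written in binary.

In~\cite{ACKWW} the error is measured along rays from the origin. An additive
approximation gives one in that sense too. Let $I$ be the set of objectives
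whose single-objective value is positive, and let $c=p^{|S|}$. Then $ce_i$ is
achievable for $i\in I$. Put
$\Lambda'=\dwc\conv(\Lambda\cup\{ce_i:i\in I\})$. An achievable $v\ge0$
satisfies $v\le(v-\eps\one)^++\eps\sum_{i\in I}e_i$, so it lies in
$(1+n\eps/c)\Lambda'$. The error along any non-negative ray is thus at most
$n^{3/2}\eps/c$, which costs only polynomially many extra bits of precision.

\subsection{Arenas and Value Iteration}

An \emph{arena} is a finite graph whose nodes are Maximizer, Minimizer, random
or terminal nodes. Exactly the terminals have no successors. A random node $s$
moves to its successor $t$ with rational probability $p(s,t)>0$. Every node has
a rational reward $r(s)\in[0,1]^n$, and $r$ is non-decreasing along edges. The
payoff of a play is the eventual value of $r$. Let $\ach_s$ be the set of
vectors that Maximizer can guarantee from $s$ as lower bounds on the expected
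payoff. Let $X_s$ be the closure of $\ach_s$.

An SG becomes an arena as follows. Turn each state-action pair into a random
node, and record the set $J\subseteq\{1,\dots,n\}$ of targets visited so far.
The reward is the indicator vector of $J$. This \emph{product arena} has $2^n$
\emph{layers} of $m$ nodes each. Only random nodes have edges that leave their
layer.

The Bellman operator acts on families $Y=(Y_s)$ of convex downward closed sets:
\[
\bel(Y)_s=\begin{cases}
\conv\bigcup_tY_t& s\text{ Maximizer},\\
\bigcap_tY_t& s\text{ Minimizer},\\
\sum_tp(s,t)Y_t& s\text{ random},\\
\dwc\{r(s)\}& s\text{ terminal}.
\end{cases}
\]
Here $t$ ranges over the successors of $s$. The operator is monotone, and
\begin{equation}\label{eq:shift}
\bel(Y+c\one)\subseteq\bel(Y)+c\one\qquad(c\ge0).
\end{equation}
\emph{Value iteration} is the sequence $L^0_s=\dwc\{r(s)\}$,
$L^{k+1}=\bel(L^k)$. One step of the iteration in~\cite{ACKWW} makes two steps
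in the product arena, so our bound covers it as well. A \emph{barrier} is a
family $Z$ of closed, convex, downward closed sets with $r(s)\in Z_s$ and
$\bel(Z)\subseteq Z$.

Fix a strategy of Maximizer. For a history $\omega$, let $g(\omega)_i$ be the
infimum, over Minimizer's strategies, of the expected $i$-th payoff after
$\omega$. If $\omega$ ends in $s$, then this \emph{guarantee} $g(\omega)$ lies
in $\ach_s$. It equals $r(s)$ at a terminal, and otherwise
\begin{equation}\label{eq:g}
g(\omega)=\min_tg(\omega t)\ \text{ at Minimizer nodes},\qquad
g(\omega)=\sum_t\lambda_t\,g(\omega t)\ \text{ at the other nodes}.
\end{equation}
The minimum is componentwise, and $\lambda$ is the distribution of the next
node.

The next two lemmas are essentially known~\cite{CFKSW,CKSW}.

\begin{lemma}[Fixpoints]\label{lem:basic}
Each $\ach_s$ is convex, downward closed and closed under $v\mapsto v^+$, and
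it contains $\inter X_s$. We have $\bel(\ach)=\ach$ and $\bel(X)=X$. The sets
$L^k_s$ increase with $k$, and their union is a dense subset of $\ach_s$. Hence
$X$ is the least barrier.
\end{lemma}

A \emph{promise strategy} of Maximizer attaches a vector, the promise, to each
history. The current promise must be at most the expected next promise,
whatever Minimizer does.

\begin{lemma}[Promises]\label{lem:promise}
Suppose that the promises are bounded above. Suppose also that, against every
strategy of Minimizer, the play almost surely reaches a node $s$ with a promise
in $\ach_s$. Then the initial promise is achievable.
\end{lemma}

An arena is \emph{stopping} if a terminal is reached almost surely under all
strategies. In such an arena only terminal rewards matter. We allow these to be
arbitrary vectors of $\Q^n$, since a translation and a positive scaling bring
them into $[0,1]^n$. For a stopping arena and any family $W$ of convex sets
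that are bounded above, Lemma~\ref{lem:promise} gives
\begin{equation}\label{eq:coind}
W\subseteq\bel(\dwc W)\quad\Longrightarrow\quad W\subseteq\ach .
\end{equation}
In particular, $\ach=X$ in stopping arenas.

\section{Example}\label{sec:example}

Take a cycle $s_1\to t_1\to s_2\to t_2\to s_1$ with reward $0$, starting in
$s_1$. At $s_i$, Maximizer may instead exit to a terminal with reward
$e_i\in\R^2$. At $t_i$, Minimizer may instead exit to a terminal with reward
$(\frac12,\frac12)$, that is, to a fair coin toss between the two targets. The
game resembles the Big Match~\cite{BlF}.

A strategy of Maximizer is given by the probabilities $x_j$ of exiting at his
$j$-th turn when Minimizer never exits. Put $d_j=x_1-x_2+\dots\pm x_j$. If
Minimizer exits right after that turn, the expected payoff is
$\frac12(1+d_j,1-d_j)$. So the strategy guarantees $(\frac12-\eps)\one$ exactly
when
\[
|d_j|\le2\eps\ \text{ for all }j,\qquad
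\sum_{j\text{ odd}}x_j\ge\tfrac12-\eps,\qquad
\sum_{j\text{ even}}x_j\ge\tfrac12-\eps .
\]
The choice $x_1=\dots=x_{2k}=1/(2k)$ works for $\eps=1/(4k)$. On the other
hand, the first condition forces $x_j\le4\eps$. This has two consequences.

First, $(\frac12,\frac12)$ is on the Pareto frontier but is not achievable.
Achievable sets of reachability games therefore need not be closed, a point
left open in~\cite{ACKWW}. In particular, computing the frontier does not
decide achievability.

Second, reaching $(\frac12-\eps)\one$ within $k$ turns requires
$4k\eps\ge1-2\eps$. So value iteration needs $\Omega(1/\eps)$ steps, and the
polynomial dependence on $1/\eps$ in Theorem~\ref{thm:approx}(a) cannot be made
logarithmic.

\section{Algorithms}\label{sec:algo}

\subsection{Exact Computation for Two Objectives}\label{sec:algo2}

For $n=1$ we duplicate the target, so let $n=2$.

\para{Preprocessing.}
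Take the states and state-action pairs as nodes, without the product. Compute
the single-objective values $\val_1(s)$ and $\val_2(s)$. If $s$ is a target
state, or one of its two values is $0$, make $s$ a terminal with reward
$(\val_1(s),\val_2(s))$. All other nodes get reward $0$.

At each new terminal, one of the two values is guaranteed by every strategy,
and Maximizer can play optimally for the other. Minimizer can hold either
objective to its value. Hence the achievable sets do not change. At every
remaining node both values are positive, so by convexity there is $c_0>0$ with
\begin{equation}\label{eq:c0}
c_0\one\in\inter X_s\qquad\text{for all non-terminal }s.
\end{equation}

\para{Polygons and candidates.}
A \emph{$k$-polygon} is the downward closure of the convex hull of at most $k$
points of $[0,1]^2$. It has at most $k+1$ edges, two of which are rays. Suppose
that all $X_s$ are polygons. A \emph{candidate} is a family $Y$ of convex
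downward closed sets with
\[
\inter X_s\subseteq Y_s\subseteq X_s\qquad\text{and}\qquad Y\subseteq\bel(Y).
\]
It is determined by the intervals in which it meets the edges of the $X_s$.
So it is described by a bounded number of reals and bits.

\para{Progress.}
Let $Y$ be a candidate and $v\in Y_s$. The pair $(s,v)$ is \emph{safe} if $s$
is terminal or $v\in\inter X_s$. In both cases $v\in\ach_s$. A \emph{move} at a
Maximizer or random node is a decomposition $v=\sum_t\lambda_tv_t$ with
$v_t\in Y_t$. Here $\lambda$ is a distribution on the successors, which must be
$p(s,\cdot)$ at a random node.

On safe pairs let $\pi_j^Y=1$ for all $j$. On the other pairs let $\pi^Y_0=0$
and
\[
\pi^Y_{j+1}(s,v)=\begin{cases}
\min_t\pi^Y_j(t,v)& s\text{ Minimizer},\\
\sup_{\text{moves}}\sum_t\lambda_t\,\pi^Y_j(t,v_t)&\text{otherwise}.
\end{cases}
\]
This is the probability with which Maximizer can reach a safe pair within $j$
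steps while keeping his promises in $Y$.

\para{Algorithm 1.}
\begin{enumerate}
\item For $k=1,2,\dots$, look for a barrier $Z$ of $k$-polygons that strictly
contains no barrier of $3k$-polygons. At the first success, output $Z$ as $X$.
\item Let $N$ be five times the total number of edges of the polygons $X_s$.
Output as $\ach$ the union of all candidates $Y$ with
$\inf_{s,v}\pi^Y_N(s,v)>0$.
\end{enumerate}
For fixed $k$ and $N$, both conditions are first-order formulas over the
ordered field of reals. They can be evaluated by quantifier
elimination~\cite{Tarski}, which also gives quantifier-free descriptions of the
outputs.

\subsection{Approximation in Any Dimension}

\para{Algorithm 2.}
Work in the product arena. Let $k=\lceil K(\eps/2)\rceil$,
$\xi=1/\lceil2k/\eps\rceil$ and $\Gamma=\{0,\xi,2\xi,\dots,1\}^n$. Starting
from $\Lambda^0=L^0$, compute
\[
\Lambda^{i+1}_s=\dwc\conv\bigl(\bel(\Lambda^i)_s\cap\Gamma\bigr),
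\]
and output $\Lambda^k$ at the initial node. No upper iteration and no analysis
of end components is needed.

\section{Correctness Proof of the Algorithms}\label{sec:correct}

The first three propositions concern the preprocessed arena of
Section~\ref{sec:algo2}.

\begin{proposition}[Finitely many vertices]\label{prop:polygon}
Every $X_s$ is a polygon.
\end{proposition}

\begin{proposition}[Recognizing the least barrier]\label{prop:least}
A barrier of $k$-polygons other than $X$ strictly contains a barrier of
$3k$-polygons.
\end{proposition}

\begin{proposition}[Achievable boundary points]\label{prop:boundary}
Every candidate $Y$ with $\inf\pi_N^Y>0$ is contained in $\ach$, and $\ach$ is
such a candidate.
\end{proposition}

\begin{proposition}[Rate]\label{prop:rate}
In the product arena, $X\subseteq L^k+\eps\one$ whenever $0<\eps\le1$ and
$k\ge K(\eps)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:exact}(a) and of the upper bounds in
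Theorem~\ref{thm:approx}]
By Propositions~\ref{prop:polygon} and~\ref{prop:least}, Step~1 of Algorithm~1
terminates and outputs $X$. The vertices are definable over $\Q$, hence
algebraic. Step~2 is correct by Proposition~\ref{prop:boundary}.

Theorem~\ref{thm:approx}(a) is Proposition~\ref{prop:rate}. For Algorithm~2,
rounding down and~\eqref{eq:shift} give
$\Lambda^i\subseteq L^i\subseteq\Lambda^i+i\xi\one$ by induction. Hence
$\Lambda^k\subseteq\ach\subseteq\Lambda^k+\eps\one$. Both $k$ and $|\Gamma|$ are
at most exponential in the input length. Whether a grid point lies in
$\bel(\Lambda^i)_s$ is a linear program of size polynomial in $|\Gamma|$ and
the input length. So the algorithm runs in exponential time. The gap problem is
solved by testing whether $v-\eps\one$ lies in the output.
\end{proof}

\subsection{The Frontier for Two Objectives}

For $w\in[0,1]$ let $\ell_w(x)=wx_1+(1-w)x_2$ and $h_s(w)=\max_{X_s}\ell_w$.
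The function $h_s$ is convex, and
$X_s=\{x:\ell_w(x)\le h_s(w)\text{ for all }w\}$.

\begin{proof}[Proof of Proposition~\ref{prop:polygon}]
We show that each $h_s$ is affine on a right neighbourhood of every
$\theta\in[0,1)$. Exchanging the objectives gives the same on the left. By
compactness, $h_s$ then has finitely many affine pieces, so $X_s$ is a polygon.

Let $a(x)=x_1-x_2$, so that $\ell_{\theta+u}=\ell_\theta+ua$. Let $z_s$ be the
point of $X_s$ that maximizes $(\ell_\theta,a)$ lexicographically. Then
$z_s\ge0$, and $a(z_s)$ is the right derivative of $h_s$ at $\theta$. The
function
\[
\varphi_s(u)=h_s(\theta+u)-\ell_{\theta+u}(z_s)
\]
is convex and non-negative, and $\varphi_s(0)=0$. So it either vanishes near
$0$ or is positive for all $u>0$. In the second case call $s$ \emph{curved}.
Assume for contradiction that some node is curved.

\begin{enumerate}
\item \emph{A curved Minimizer node $s$ has a successor $t$ with $z_t=z_s$.}

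Suppose not. Give a point $x$ the coordinates
$(a(x-z_s),\ell_\theta(x-z_s))$. We show that the set $X_t$ of every successor
contains a point with coordinates $(\alpha,0)$, where $\alpha>0$. All these
sets are convex and contain $z_s$, so their intersection $X_s$ then contains
such a point as well. This contradicts the choice of $z_s$.

Let $z_t$ have coordinates $(\alpha_t,b_t)$. Since $z_s\in X_t$ and
$z_t\ne z_s$, either $b_t=0<\alpha_t$, and we are done, or $b_t>0$. In the
latter case take $u>0$ with $u|\alpha_t|<b_t$. As $\varphi_s(u)>0$, the set
$X_s\subseteq X_t$ contains a point $(\alpha',b')$ with $0\le-b'<u\alpha'$.
Combine this point and $z_t$ with weights proportional to $b_t$ and $-b'$. The
second coordinate of the result is $0$. The first is a positive multiple of
$b_t\alpha'-b'\alpha_t\ge\alpha'(b_t-u|\alpha_t|)>0$.

\item \emph{Choice of a direction.}

Let $t$ be a successor of a Maximizer node $s$ with $z_t\ne z_s$. As
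$X_t\subseteq X_s$, the value and right derivative of $h_t$ at $\theta$ are
lexicographically smaller than those of $h_s$. Fix $u>0$ so small that
$w=\theta+u$ satisfies $h_t(w)<h_s(w)$ for all such pairs. Let $E$ be the set
of nodes that maximize $\varphi_s(u)$. Taking $u$ small enough, we may assume
that all nodes of $E$ are curved. Then $E$ contains no terminal, and
$h_s(w)\ge\varphi_s(u)>0$ for $s\in E$.

\item \emph{Successors of a node $s\in E$.}

If $s$ is random, then $\varphi_s=\sum_tp(s,t)\varphi_t$, so all successors lie
in $E$. If $s$ is a Maximizer node, every successor with $h_t(w)=h_s(w)$ has
$z_t=z_s$ by Step~2, and so lies in $E$. If $s$ is a Minimizer node, the
successor from Step~1 has $\varphi_t(u)\ge\varphi_s(u)$, because
$X_t\supseteq X_s$. So it lies in $E$ and has $h_t(w)=h_s(w)$.

\item \emph{A smaller barrier.}

Let $Z_s=\{x\in X_s:\ell_w(x)\le h_s(w)-c\}$ for $s\in E$, and let $Z_s=X_s$
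otherwise. For small $c>0$, Step~3 gives $\bel(Z)\subseteq Z$, and Step~2 gives
$r(s)\in Z_s$. So $Z$ is a barrier strictly inside $X$, contrary to
Lemma~\ref{lem:basic}.\qedhere
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:least}]
Let $Z\supsetneq X$ be a barrier of $k$-polygons. Let $c>0$ be least with
$Z\subseteq X+c\one$. For $0<c'<c$ put $Z'=Z\cap(X+c'\one)$. This is a barrier
by~\eqref{eq:shift}, and $Z'\ne Z$ by the choice of $c$.

Consider the inequality that defines an edge of $X_s+c\one$. If it is strict at
all vertices of $Z_s$, then its counterpart for $X_s+c'\one$ holds on all of
$Z_s$ once $c'$ is close to $c$. Each vertex of $Z_s$ lies on at most two edges
of $X_s+c\one$, so at most $2k$ inequalities remain. Thus $Z'_s$ has at most
$3k+1$ edges and $3k$ vertices. It is downward closed and closed under
$v\mapsto v^+$, so its vertices lie in $[0,1]^2$.
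\end{proof}

\subsection{The Achievable Set for Two Objectives}

\begin{proof}[Proof of Proposition~\ref{prop:boundary}]
Let $Y$ be a candidate with $\pi^Y_N\ge c>0$. Maximizer plays in rounds of $N$
steps. He keeps his promise in $Y$ and chooses moves within $c/(2N)$ of the
suprema that define $\pi_N^Y,\dots,\pi_1^Y$. Each round reaches a safe pair
with probability at least $c/2$. So $Y\subseteq\ach$ by
Lemma~\ref{lem:promise}.

The family $\ach$ is a candidate by Lemma~\ref{lem:basic}. Write $\pi_j$ for
$\pi_j^\ach$, and note that $\pi_j\le\pi_{j+1}$. It remains to show that
$\inf\pi_j>0$ for some $j\le N$.

\begin{enumerate}
\item \emph{Each $\pi_j(s,\cdot)$ is concave and non-increasing.}

Concavity needs checking only at a proper convex combination that is not safe.
Its two constituents are then not safe either, which settles $j=0$. For the
induction step, a minimum of concave functions is concave. Two moves
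$(\lambda'_t,v'_t)$ and $(\lambda''_t,v''_t)$ combine to the move given by
\[
\lambda_t=\mu\lambda'_t+(1-\mu)\lambda''_t,\qquad
\lambda_tv_t=\mu\lambda'_tv'_t+(1-\mu)\lambda''_tv''_t ,
\]
and the induction hypothesis applies to each $v_t$. Finally, a non-negative
concave function on a downward closed set is non-increasing.

\item \emph{Choice of $j$.}

Each edge of $X_s$ meets $\ach_s$ in an interval. On this interval consider up
to five numbers: the value of $\pi_j(s,\cdot)$ at a fixed relative interior
point, its values at the included endpoints, and its limits at the finite ends.
Each number is non-decreasing in $j$. So for some $j\le N$, none of them changes
from zero to positive between $j$ and $j+1$. Fix this $j$.

A non-negative concave function that vanishes at a relative interior point of
an interval vanishes on the whole interval. Hence every zero of $\pi_j$ is a
zero of $\pi_{j+1}$. The same holds for zero limits at the ends of the
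intervals.

\item \emph{$\pi_j$ has no zero.}

Suppose that $\pi_j(s,v)=0$, and fix a strategy achieving $v$ from $s$. Then
$\pi_j(s,g(s))=0$ by Step~1. Let $\omega$ be any history, ending in $s'$, with
$\pi_j(s',g(\omega))=0$. Then $s'$ is not terminal, and
$\pi_{j+1}(s',g(\omega))=0$.

If $s'$ is a Maximizer or random node, then~\eqref{eq:g} is a move. So
$\pi_j(t,g(\omega t))=0$ for every successor $t$ that has positive probability.
If $s'$ is a Minimizer node, this holds for some $t$, because
$g(\omega t)\ge g(\omega)$. Minimizer can therefore avoid the terminals
forever, and $g(s)=0$. By~\eqref{eq:c0} the pair $(s,g(s))$ is safe, a
contradiction.

\item \emph{A zero limit yields a trap.}

Suppose that $\inf\pi_j=0$. A positive concave function is bounded away from
zero near every point of its interval. By Step~1, the infinite end of a ray
causes no problem either. So $\pi_j(s^*,\cdot)$ tends to $0$ at an excluded
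finite end of an interval of some node $s^*$. Let this interval lie on the line
$\ell_w=h_{s^*}(w)$. Let $i$ be a coordinate that strictly increases along it
towards that end. For every node $s$ put
\[
I_s=\{v\in\ach_s:\ell_w(v)=h_s(w)\},\qquad b_s=\sup\{v_i:v\in I_s\}.
\]
Let $E$ be the set of nodes $s$ with $I_s\ne\emptyset$ such that
$\pi_j(s,v)\to0$ along some sequence in $I_s$ with $v_i\to b_s$. It contains
$s^*$ and no terminal. For $s\in E$, Step~3 shows that $I_s$ is a
non-degenerate interval whose end at $b_s$ is excluded. By Step~2, both $\pi_j$
and $\pi_{j+1}$ tend to $0$ at this end. We examine the successors of
$s\in E$.
\begin{itemize}
\item Let $s$ be random. Then $I_s=\sum_tp(s,t)I_t$ and
$b_s=\sum_tp(s,t)b_t$. Let $v_t\in I_t$ vary so that $(v_t)_i\to b_t$. Then
\[
\sum_tp(s,t)\,\pi_j(t,v_t)\le\pi_{j+1}\Bigl(s,\sum_tp(s,t)v_t\Bigr)\to0 ,
\]
so all successors lie in $E$.
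\item Let $s$ be a Maximizer node. Call a successor $t$ \emph{tight} if
$h_t(w)=h_s(w)$ and $I_t\ne\emptyset$. Then $I_t\subseteq I_s$. If moreover
$b_t=b_s$, then $t\in E$, because $\pi_j(t,v)\le\pi_{j+1}(s,v)$. Hence there is
$\eta>0$, independent of $s$, such that $b_t\le b_s-\eta$ for all tight
successors $t\notin E$.
\item Let $s$ be a Minimizer node. For some successor $t$ we have
$\pi_j(t,v)\to0$ along a sequence of distinct points of $I_s$ with
$v_i\to b_s$. Almost all of these collinear points lie on the boundary of
$X_t$. So their line supports $X_t$, that is, $h_t(w)=h_s(w)$ and
$I_s\subseteq I_t$. By Step~3 and concavity, their limit is not in $I_t$. Thus
$b_t=b_s$ and $t\in E$. Let Minimizer choose this $t$ at $s$.
\end{itemize}

\item \emph{The trap contradicts achievability.}

Take $v\in I_{s^*}$ with $b_{s^*}-v_i<\eta c_0$, and fix a strategy achieving
$v$. Then $g(s^*)\in I_{s^*}$. Let Minimizer play as in Step~4, and stop the
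play when it leaves $E$. By~\eqref{eq:g} and induction, $g(\omega)\in I_s$ for
every history $\omega$ of positive probability that ends in $s$, and Maximizer
uses only tight successors.

Put $d(\omega)=b_s-g(\omega)_i$ if $s\in E$, and $d(\omega)=\eta$ otherwise. By
\eqref{eq:g} and Step~4, $d$ is a non-negative supermartingale. It starts below
$\eta c_0$, so the play leaves $E$ with probability less than $c_0$. Plays that
stay in $E$ have payoff $0$. Hence $v\le c_0\one$, and $v$ is an interior point
by~\eqref{eq:c0}. This contradicts $v\in I_{s^*}$.\qedhere
\end{enumerate}
\end{proof}

\subsection{The Convergence Rate}

\begin{proof}[Proof of Proposition~\ref{prop:rate}]
We find an iterate that is almost a barrier and turn it into a barrier. Put
\[
\beta=\frac{\eps}{2n+2},\qquad C=mp^{-m},\qquad
\kappa=\frac{p\beta^2}{2C},\qquad\zeta=\kappa^{m+1}.
\]
Then $K(\eps)=2^nm(2/\zeta)^n$. Every $L^k_s$ is the downward closure of a
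compact convex subset of $[0,1]^n$.

\begin{enumerate}
\item \emph{Some $L=L^k$ with $k\le K(\eps)$ satisfies
$\bel(L)\subseteq L+\zeta\one$.}

If this fails for $k$, there are $s$ and $v\in L_s^{k+1}\cap[0,1]^n$ with
$v-\zeta\one\notin L^k_s$. The cube between $v-\zeta\one$ and $v$ then lies in
$(L^{k+1}_s\setminus L^k_s)\cap[-1,1]^n$. By comparing volumes, this happens at
most $(2/\zeta)^n$ times for each of the $2^nm$ nodes.

\item \emph{Regularization.}

Let $\Delta$ be the set of probability vectors in $\R^n$. For $w\in\Delta$ put
\[
q_w(v)=w\cdot v-\beta|v|^2,\qquad H_s(w)=\max_{L_s}q_w,\qquad
h_s(w)=\max_{v\in L_s}w\cdot v .
\]
Both maxima are attained in $[0,1]^n$, so $0\le H_s\le h_s\le H_s+n\beta$. If
$v\in\bel(L)_s$ and $v\ge0$, then $(v-\zeta\one)^+\in L_s$, and therefore
\begin{equation}\label{eq:almost}
q_w(v)\le H_s(w)+\zeta .
\end{equation}
At a Maximizer node this gives $H_t\le H_s+\zeta$ for all successors $t$. At a
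random node it gives $\sum_tp(s,t)H_t\le H_s+\zeta$, since $q_w$ is concave.

\item \emph{Splitting.} For a Minimizer node $s$ and $w\in\Delta$, we claim
that there is a convex combination $w=\sum_t\lambda_tw_t$ with $w_t\in\Delta$
whose variance $V_s(w)=\sum_t\lambda_t|w_t-w|^2$ satisfies
\begin{equation}\label{eq:split}
\sum_t\lambda_tH_t(w_t)\le H_s(w)+\zeta,\qquad
\min_tH_t(w)\le H_s(w)+\zeta+\frac{V_s(w)}{4\beta}.
\end{equation}

Let $v\ge0$ maximize $q_w$ on $\bigcap_tL_t$. The sets $L_t$ have a common
interior point. So the normal cone of their intersection at $v$ is the sum of
their normal cones~\cite[Cor.~23.8.1]{Rock}. Thus $w-2\beta v=\sum_t\nu_t$,
where $\nu_t$ is an outer normal of $L_t$ at $v$. We have $\nu_t\ge0$ because
$L_t$ is downward closed.

If all $\nu_t$ vanish, take $w_t=w$ and any $\lambda$. Otherwise discard the
successors with $\nu_t=0$, take $\lambda_t$ proportional to $\one\cdot\nu_t$,
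and put $w_t=2\beta v+\nu_t/\lambda_t$. In both cases $w_t\in\Delta$,
$\sum_t\lambda_tw_t=w$, and $w_t-2\beta v$ is an outer normal of $L_t$ at $v$.
For $x\in L_t$ and $w'\in\Delta$ we get
\begin{align*}
q_{w'}(x)-q_{w'}(v)&=(w'-2\beta v)\cdot(x-v)-\beta|x-v|^2\\
&\le(w'-w_t)\cdot(x-v)-\beta|x-v|^2\le\frac{|w'-w_t|^2}{4\beta}.
\end{align*}
Take $w'=w_t$ and $w'=w$ in turn, average over $t$, and
apply~\eqref{eq:almost}. This gives the two inequalities in~\eqref{eq:split}.

\item \emph{Separating scales.}

Fix $w$ and a layer. As the layer has $m$ nodes, there is $j\in\{0,\dots,m\}$
such that none of its Minimizer nodes has $V_s(w)\in(\kappa^{j+1},\kappa^j]$.
Call a node of the layer \emph{free} if it is a Minimizer node with
$V_s(w)>\kappa^j$, or a random node with a successor outside the layer.

Define an MDP on the layer. Every node $s$ may stop and collect $H_s(w)$. Free
nodes must stop. A Maximizer node may also move to any successor, and a
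non-free random node may follow its distribution. A non-free Minimizer node may
move to one fixed successor that minimizes $H_t(w)$. By Steps~2 and~3, each move
raises the expectation of $H$ by at most
$\zeta+\kappa^{j+1}/(4\beta)\le\kappa^{j+1}/\beta$.

Let $u_s$ be the maximal expected amount collected from $s$, where never
stopping yields $0$. This is a reachability problem in a finite MDP, so it has
an optimal memoryless deterministic policy. Change the policy to stop at once
at the nodes from which it would never stop. It stays optimal because $H\ge0$.
It now stops within $m$ moves with probability at least $p^m$ from every node,
so it makes at most $C$ moves in expectation. Hence
\[
H_s(w)\le u_s\le H_s(w)+C\kappa^{j+1}/\beta=H_s(w)+p\beta\kappa^j/2 .
\]
Put $G_s(w)=u_s-p\beta\kappa^j/2$. No move of the MDP raises the expectation of
$G$, and
\begin{equation}\label{eq:G}
G_s(w)\le H_s(w),\qquad H_s(w)+\zeta\le G_s(w)+p\beta\kappa^j .
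\end{equation}

\item \emph{The barrier.}

For a node $s$ in layer $J$ define
\[
U_s(w)=G_s(w)+\beta\bigl(2n+2-|J|-|w|^2\bigr),\qquad
Z_s=\{v:w\cdot v\le U_s(w)\text{ for all }w\in\Delta\}.
\]
Step~2 and~\eqref{eq:G} give $h_s\le U_s\le h_s+\eps$. Hence
$L\subseteq Z\subseteq L+\eps\one$.

Let $v\in\bel(Z)_s$ and $w\in\Delta$. We check that $w\cdot v\le U_s(w)$. If
$s$ is not free for $w$, this holds because the moves of the MDP do not raise
$G$. If $s$ is a free random node, then $|J|$ grows with probability at least
$p$. So~\eqref{eq:G} gives
\[
w\cdot v\le\sum_tp(s,t)U_t(w)\le U_s(w)+p\beta\kappa^j-p\beta\le U_s(w).
\]
If $s$ is a free Minimizer node, then
$\sum_t\lambda_t|w_t|^2=|w|^2+V_s(w)$. So~\eqref{eq:split} and~\eqref{eq:G}
give
\[
w\cdot v\le\sum_t\lambda_tU_t(w_t)\le U_s(w)+p\beta\kappa^j-\beta V_s(w)
\le U_s(w).
\]
For the successors we used only $G\le H$, so it does not matter which scales
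were chosen for them. Thus $Z$ is a barrier, and
$X\subseteq Z\subseteq L+\eps\one$.\qedhere
\end{enumerate}
\end{proof}

\section{Lower Bounds for Three Objectives}\label{sec:lower}

We simulate machines by programs with one rational register, programs by
systems of inclusions between planar sets, and these systems by games. We begin
with the last step.

\subsection{From Planar Systems to Games}

Write $U\sqsubseteq V$ for $U\subseteq\dwc V$. A \emph{planar system} has
finitely many variables. Each variable $K$ has one or more rules of the forms
\[
K\sqsubseteq\{c\},\qquad K\sqsubseteq\conv(K'\cup K''),\qquad
K\sqsubseteq\mu K'+(1-\mu)K'',\qquad K\sqsubseteq DK'.
\]
Here $c\in\Q^2$, the matrix $D$ is diagonal, and $\mu$ and the diagonal entries
of $D$ are rationals in $(0,1)$. Nested expressions abbreviate auxiliary
variables. The system is \emph{guarded} if every cycle of dependencies uses a
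rule of the last kind. A \emph{solution} assigns to each variable a bounded
convex set $Y_K\subseteq\R^2$, possibly empty, so that all rules hold.

We represent a planar set by its preimage under the map
$Av=(v_1+v_3,\,v_2+v_3)$, which is a cylinder in $\R^3$. Minimizer can cut a
cylinder with a half-space. Adding a long segment then extends the
cross-section in a new direction. Three such steps implement $D$.

\begin{lemma}[Simulation]\label{lem:sim}
From a guarded system and a rational $B>0$, one can construct in polynomial
time a stopping arena of dimension three, with a node for each variable, such
that:
\begin{enumerate}
\item[(a)] if $Y$ is a solution inside $[-B,B]^2$ and $x\in Y_K$, then
$(x,0)\in\ach_K$;
\item[(b)] there is a solution $Y$ with $A\ach_K\sqsubseteq Y_K$ for all $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Construction.} A \emph{segment node} is a Maximizer node that chooses
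between two terminals, whose rewards are the ends of the segment. A variable
becomes a Minimizer node that chooses one of its rules. A rule of the first
kind becomes the segment node for $\{v:Av=c,\ |v_3|\le B\}$. A rule of the
second kind becomes a Maximizer node with successors $K'$ and $K''$. A rule of
the third kind becomes a random node that moves to them with probabilities
$\mu$ and $1-\mu$.

Now consider a rule $K\sqsubseteq DK'$ with $D=\diag(\alpha_1,\alpha_2)$. Let
$\mu=(2+\max_i\alpha_i)/3$. Then $\mu<1$ and $c_i:=\mu^3/\alpha_i\ge1$. Put
\[
A_0=A,\quad
A_1=\begin{pmatrix}c_1&0&1\\0&1&1\end{pmatrix},\quad
A_2=\begin{pmatrix}c_1&0&1\\0&c_2&1\end{pmatrix},\quad
A_3=\begin{pmatrix}c_1&0&c_1\\0&c_2&c_2\end{pmatrix}=\mu^3D^{-1}A .
\]
The matrix $A_i-A_{i-1}$ is non-negative and vanishes outside column $i$. Let
$u_i$ span $\ker A_i$, with maximum norm $4B/(1-\mu)$. Let $g_0$ be the node of
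$K'$. For $i=1,2,3$ add the following nodes.
\begin{itemize}
\item A Minimizer node $m_i$ chooses between $g_{i-1}$ and a terminal with
reward $2B(\one-e_i)$.
\item A random node $g_i$ moves to $m_i$ with probability $\mu$. Otherwise it
moves to the segment node for $[-u_i,u_i]$.
\end{itemize}
The rule becomes the node $g_3$. Every cycle of the arena passes through one of
these random nodes, so the arena is stopping.

\emph{Proof of (a).} For a variable or rule node $s$, let $C_s$ be the value
under $Y$ of the variable or of the right-hand side. Define
\[
W_s=\{v:Av\in C_s,\ |v_3|\le B\}.
\]
Inside a gadget define
\[
W_{g_i}=\{v:A_iv\in\mu^iY_{K'},\ |v_3|\le B\},\qquad
W_{m_i}=\{v\in W_{g_{i-1}}:v_i=0\}.
\]
The definitions agree at $g_0$ and $g_3$, and the gadget sets lie in
$[-2B,2B]^3$. Give segment nodes their segments and terminals their rewards.
By~\eqref{eq:coind}, it suffices to check that $W\subseteq\bel(\dwc W)$.

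At a variable, and at a rule of the second or third kind, we lift the planar
inequality or decomposition while keeping $v_3$ fixed. At $m_i$, at segment
nodes and at terminals, the inclusion is immediate. Finally, let
$v\in W_{g_i}$ and $x=A_iv/\mu\in\mu^{i-1}Y_{K'}$. There is a unique $v'$ with
$v'_i=0$ and $A_{i-1}v'=x$. Its third coordinate is $x_1$, $x_2$ or $0$ for
$i=1,2,3$ respectively, so $v'\in W_{m_i}$. As $v_i'=0$, we also have
$A_iv'=x$. Hence $u=(v-\mu v')/(1-\mu)$ lies in $\ker A_i$ and has maximum norm
at most $4B/(1-\mu)$. So $v=\mu v'+(1-\mu)u$ with $u\in[-u_i,u_i]$, as
required.

\emph{Proof of (b).} Let all rewards lie in $[-M,M]^3$, and put
$Y_K=A(\ach_K\cap[-M,M]^3)$. Then $Y_K$ and $A\ach_K$ have the same downward
closure. The first three kinds of rules hold because $\ach=\bel(\ach)$ and $A$
is linear and monotone.

In a gadget, each $v\in\ach_{g_i}$ satisfies $v\le\mu v'+(1-\mu)u$ for some
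$u\in\ker A_i$ and some $v'\in\ach_{g_{i-1}}$ with $v'_i\le0$. Therefore
$A_iv\le\mu A_iv'\le\mu A_{i-1}v'$. Applying this three times gives
$A_3\ach_{g_3}\sqsubseteq\mu^3A\ach_{K'}$, which is the same as
$A\ach_{g_3}\sqsubseteq DA\ach_{K'}$.
\end{proof}

To obtain an SG, add three absorbing target states and a sink. Replace a
terminal with reward $r$ by a move that goes to target $i$ with probability
$(r_i+M)/(6M)$, and to the sink otherwise. This SG is stopping, and
\begin{equation}\label{eq:norm}
v\text{ is achievable in the arena}\iff
\frac{v+M\one}{6M}\text{ is achievable in the SG}.
\end{equation}

\subsection{From Register Programs to Planar Systems}

Put
\[
\gamma(t)=(2t,-t^2),\qquad f_t(x)=tx_1+x_2,\qquad D_\rho=\diag(\rho,\rho^2).
\]
Then $f_t(\gamma(t'))=t^2-(t-t')^2$ and $D_\rho\gamma(t)=\gamma(\rho t)$.
Below, $\rho$ always denotes a rational in $(0,1)$. A \emph{code set} is built
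from $\{1\}$ by finitely many operations
\[
\Sigma\mapsto\rho\Sigma,\qquad\Sigma\mapsto\Sigma\cup\rho\Sigma,\qquad
\Sigma\mapsto\Sigma^*=\{0\}\cup\bigcup_{j\ge0}\rho^j\Sigma .
\]
It is a compact subset of $[0,1]$, and we represent it by its sequence of
operations. Let $P(\Sigma)=\conv\gamma(\Sigma)$.

\begin{lemma}[Code sets]\label{lem:code}
For a code set $\Sigma$ and a rational $c>0$, there is a guarded system of
linear size with a variable $K$ such that $Y_K=cP(\Sigma)$ in one solution, and
$Y_K\sqsubseteq cP(\Sigma)$ in every solution.
\end{lemma}

\begin{proof}
For $\{1\}$ use $K\sqsubseteq\{c\gamma(1)\}$. If $K'$ is the variable for
$\Sigma$, use
\[
K\sqsubseteq D_\rho K',\qquad K\sqsubseteq\conv(K'\cup D_\rho K'),\qquad
K\sqsubseteq\conv(K'\cup D_\rho K)
\]
for the three operations. The intended sets form a solution, since
$\Sigma^*=\Sigma\cup\rho\Sigma^*$. The upper bound needs proof only for the
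last rule. As $Y_K$ is bounded, $Y_K\sqsubseteq cP(\Sigma^*)+b\one$ for some
$b\ge0$. The rule then gives the same relation with $\rho b$ in place of $b$.
Iterate, and use that $\dwc(cP(\Sigma^*))$ is closed.
\end{proof}

We may therefore write $cP(\Sigma)$ on the right-hand side of a rule.

A \emph{program} has finitely many labels $q$ and one register $t$. It starts
at a label $q_0$ with $t=1$ and is played by Prover and Refuter. Each label
carries one of the instructions in the table below. Prover wins all infinite
plays. We require that every cycle of labels contains a \textsf{mul} or a
\textsf{div}.

Given a code set $\Theta$, we translate the program into a guarded system with
a variable $K_q$ for each label. In the table, $c_\rho=1+\rho+\rho^2+\rho^3$.
\begin{center}\small
\begin{tabular}{lll}
instruction & meaning & rules for $K_q$\\\hline
$\mathsf{or}(q',q'')$ & Prover picks the next label &
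 $K_q\sqsubseteq\conv(K_{q'}\cup K_{q''})$\\
$\mathsf{and}(q',q'')$ & Refuter picks the next label &
 $K_q\sqsubseteq K_{q'}$ and $K_q\sqsubseteq K_{q''}$\\
$\mathsf{test}(\Sigma)$ & stop; Prover wins iff $t\in\Sigma$ &
 $K_q\sqsubseteq P(\Sigma)$\\
$\mathsf{div}(\rho,q')$ & $t:=t/\rho$; go to $q'$ &
 $K_q\sqsubseteq D_\rho K_{q'}$\\
$\mathsf{mul}(\rho,q')$ & $t:=\rho t$; go to $q'$ &
 $K_q\sqsubseteq\rho\,\diag(\rho^2,\rho)K_{q'}+(1-\rho)\,c_\rho P(\Theta)$
\end{tabular}
\end{center}
Here $K\sqsubseteq K'$ stands for $K\sqsubseteq\conv(K'\cup K')$. Apply
Lemma~\ref{lem:sim} with $B=8$, take $K_{q_0}$ as the initial node, and let
$v^*=(\gamma(1),0)=(2,-1,0)$.

\begin{lemma}[Programs]\label{lem:prog}\leavevmode
\begin{enumerate}
\item[(a)] Suppose that Prover has a winning strategy under which $t\le1$
always, and $t\in\Theta$ before every \textsf{mul}. Then $v^*$ is achievable.
\item[(b)] Suppose that Refuter can force a test with
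$\dist(t,\Sigma)\ge\eta$ after at most $N$ instructions \textsf{mul} and
\textsf{div}, all with $\rho\ge\rho_0$. Then $v^*-b\one$ is not achievable for
any $b<\rho_0^{2N}\eta^2/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Give $K_q$ the convex hull of all $\gamma(t)$ such that $(q,t)$ occurs
under Prover's strategy. Give the auxiliary variables their intended values.
All these sets lie in $[-8,8]^2$. It suffices to check each rule on the points
$\gamma(t)$. For \textsf{mul} we use
\[
\rho\,\diag(\rho^2,\rho)\,\gamma(\rho t)=\rho^4\gamma(t),\qquad
(1-\rho)c_\rho=1-\rho^4,\qquad\gamma(t)\in P(\Theta).
\]
The other rules are immediate. Now apply Lemma~\ref{lem:sim}(a).

(b) Take the solution $Y$ from Lemma~\ref{lem:sim}(b), and put
$d_q(t)=t^2-\sup f_t(Y_{K_q})$. The five kinds of rules give, in the order of
the table, the following lower bounds on $d_q(t)$:
\[
\min(d_{q'}(t),d_{q''}(t)),\quad\max(d_{q'}(t),d_{q''}(t)),\quad
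\dist(t,\Sigma)^2,\quad\rho^2d_{q'}(t/\rho),\quad\rho^2d_{q'}(\rho t).
\]
For the last two we used
\[
f_t(D_\rho x)=\rho^2f_{t/\rho}(x),\qquad
f_t\bigl(\rho\,\diag(\rho^2,\rho)x\bigr)=\rho^2f_{\rho t}(x),\qquad
f_t\le t^2\text{ on }P(\Theta).
\]
Backward induction on the finite tree of Refuter's strategy gives
$d_{q_0}(1)\ge\rho_0^{2N}\eta^2$. If $v^*-b\one$ is achievable, then
$1-4b=f_1(A(v^*-b\one))\le1-d_{q_0}(1)$. This proves the claim.
\end{proof}

\subsection{From Machines to Register Programs}

We use three macros.
\begin{itemize}
\item To \emph{branch} on whether $t\in\Sigma_0$ or $t\in\Sigma_1$, use
$\mathsf{or}(\mathsf{and}(\mathsf{test}(\Sigma_0),q'),
\mathsf{and}(\mathsf{test}(\Sigma_1),q''))$. Prover names the case, and Refuter
can send a false claim to a failing test.
\item To \emph{reject}, use
$\mathsf{and}(\mathsf{test}(\{1\}),\mathsf{test}(\{\frac12\}))$. Refuter can
then force a test at distance at least $\frac14$.
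\item To meet the requirement on cycles, begin each simulated step by
multiplying and then dividing by the number $\rho_1$ chosen below.
\end{itemize}
In both proofs, the case $n>3$ follows by adding objectives with threshold $0$.

\begin{proof}[Proof of Theorem~\ref{thm:exact}(b)]
It is $\Pi^0_1$-complete to decide whether a deterministic two-counter machine,
started with both counters at zero, runs forever~\cite{Minsky}. Let
$\rho_1=\frac12$ and $\rho_2=\frac13$. Store the counter values $(a_1,a_2)$ as
$t=\rho_1^{a_1}\rho_2^{a_2}$. These numbers together with $0$ form a code set
$\Theta$.

An increment is a \textsf{mul}, and a decrement of a positive counter is a
\textsf{div}. The first counter is zero iff
$t\in\{0\}\cup\{\rho_2^j:j\ge0\}$, and positive iff $t\in\rho_1\Theta$. The
second counter is symmetric. So zero tests are branches. On halting, the
program rejects.

If the machine runs forever, Prover wins by branching truthfully, and $v^*$ is
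achievable by Lemma~\ref{lem:prog}(a). If it halts, Refuter follows the run and
challenges the first false claim. This gives finitely many plays, each ending
in a failed test. Code sets are compact, so all these tests fail by a positive
distance. By Lemma~\ref{lem:prog}(b), $v^*$ is not achievable. With
\eqref{eq:norm}, this proves $\Pi^0_1$-hardness for stopping games.

In a stopping game the achievable set is closed. So a vector is not achievable
iff, for some rational $\eps>0$, it lies outside $\Lambda+\eps\one$, where
$\Lambda$ is the output of Algorithm~2. This gives membership in $\Pi^0_1$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:approx}(b)]
Alternating polynomial space equals EXPTIME~\cite{CKS}. Fix an alternating
machine for an EXPTIME-complete language that halts on all branches and uses
$d$ binary cells, where $d$ is polynomial in the input length. The labels of
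the program store the control state and the head position. The program first
writes the input on an all-zero tape and then simulates the machine.

Choose an integer $N$ with polynomially many bits that bounds the number of
\textsf{mul} and \textsf{div} instructions along any branch. There are at most
three per simulated step. Put
\[
\eta=\frac1{4^{d+1}N},\qquad\rho_i=1-2^i\eta\quad(1\le i\le d).
\]
Store the tape $a\in\{0,1\}^d$ as $t=\prod_i\rho_i^{a_i}$, and let $\Theta$ be
the set of these numbers. We have
\[
0\le t-\Bigl(1-\eta\sum_ia_i2^i\Bigr)\le(2^{d+1}\eta)^2\le\eta .
\]
So the codes of different tapes differ by at least $\eta$.

The set $\Theta$, and its subsets given by $a_i=0$ or by $a_i=1$, are code sets
built with at most $d$ operations. Reading a cell is a branch, and changing it
is a \textsf{mul} or a \textsf{div}. Existential and universal choices are
\textsf{or} and \textsf{and}. Acceptance is $\mathsf{test}(\Theta)$, and
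rejection uses the macro above. The construction takes polynomial time.

If the machine accepts, then $v^*$ is achievable by Lemma~\ref{lem:prog}(a). If
it rejects, Refuter follows a rejecting strategy and challenges false claims.
Lemma~\ref{lem:prog}(b) applies with $\rho_0=1-1/(4N)$, for which
$\rho_0^{2N}\ge\frac12$. Hence $v^*-(\eta^2/9)\one$ is not achievable.
By~\eqref{eq:norm}, we obtain an instance of the gap problem with
$\eps=\eta^2/(54M)$, which has polynomially many bits.
\end{proof}

\section{Conclusion}\label{sec:conc}

Generalized-reachability games can be solved exactly for two objectives and not
for three, with or without the stopping assumption. In every dimension, plain
value iteration approximates the frontier at an explicit rate. From dimension
three on, approximation is EXPTIME-complete.

Two quantitative questions remain. We have no bound on the number of vertices
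for $n=2$, and hence no complexity bound for Algorithm~1. Also, the worst-case
exponent of $1/\eps$ in the number of iterations is only shown to lie between
$1$ and $2n(m+1)$.

\begin{thebibliography}{99}\small
\bibitem{ACKWW} P.~Ashok, K.~Chatterjee, J.~K\v{r}et\'insk\'y, M.~Weininger,
T.~Winkler. Approximating values of generalized-reachability stochastic games.
\emph{LICS} 2020. arXiv:1908.05106.
\bibitem{AM} R.~Aumann, M.~Maschler. \emph{Repeated Games with Incomplete
Information}. MIT Press, 1995.
\bibitem{BlF} D.~Blackwell, T.~Ferguson. The big match. \emph{Ann.\ Math.\
Statist.} 39, 1968.
\bibitem{BF} R.~Brenguier, V.~Forejt. Decidability results for multi-objective
stochastic games. \emph{ATVA} 2016. arXiv:1605.03811.
\bibitem{CKS} A.~Chandra, D.~Kozen, L.~Stockmeyer. Alternation. \emph{J.~ACM}
28, 1981.
\bibitem{CFKSW} T.~Chen, V.~Forejt, M.~Kwiatkowska, A.~Simaitis, C.~Wiltsche.
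On stochastic games with multiple objectives. \emph{MFCS} 2013.
\bibitem{CKSW} T.~Chen, M.~Kwiatkowska, A.~Simaitis, C.~Wiltsche. Synthesis for
multi-objective stochastic games: an application to autonomous urban driving.
\emph{QEST} 2013.
\bibitem{Condon} A.~Condon. The complexity of stochastic games. \emph{Inf.\
Comput.} 96, 1992.
\bibitem{EKVY} K.~Etessami, M.~Kwiatkowska, M.~Vardi, M.~Yannakakis.
Multi-objective model checking of Markov decision processes. \emph{LMCS} 4,
2008.
\bibitem{GLM} M.~Graf, A.~Lin, R.~Majumdar. Solving qualitative multi-objective
stochastic games. arXiv:2602.12927, 2026.
\bibitem{KKKW} E.~Kelmendi, J.~Kr\"amer, J.~K\v{r}et\'insk\'y, M.~Weininger.
Value iteration for simple stochastic games: stopping criterion and learning
algorithm. \emph{CAV} 2018.
\bibitem{Kuhn} H.~Kuhn. Extensive games and the problem of information.
\emph{Contributions to the Theory of Games II}, 1953.
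\bibitem{Minsky} M.~Minsky. \emph{Computation: Finite and Infinite Machines}.
Prentice-Hall, 1967.
\bibitem{Mon19} D.~Monniaux. On the decidability of the existence of polyhedral
invariants in transition systems. \emph{Acta Inform.} 56, 2019.
arXiv:1709.04382.
\bibitem{Mon26} D.~Monniaux. The existence of polyhedral invariants is
undecidable for linear systems. arXiv:2609.31146, 2026.
\bibitem{Rock} R.~T.~Rockafellar. \emph{Convex Analysis}. Princeton University
Press, 1970.
\bibitem{RV} D.~Rosenberg, N.~Vieille. The maxmin of recursive games with
incomplete information on one side. \emph{Math.\ Oper.\ Res.} 25, 2000.
\bibitem{Tarski} A.~Tarski. \emph{A Decision Method for Elementary Algebra and
Geometry}. University of California Press, 1951.
\bibitem{WW} T.~Winkler, M.~Weininger. Stochastic games with disjunctions of
multiple objectives. arXiv:2109.08317, 2021.
\end{thebibliography}

\appendix
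\section{Technical Proofs}

\subsection{Proof of Lemma~\ref{lem:basic}}

The set $\ach_s$ is the downward closure of the guarantees $g(s)\in[0,1]^n$ of
all strategies. It is therefore closed under $v\mapsto v^+$. It also contains
$X_s-c\one$ for every $c>0$, and hence $\inter X_s$. It is convex because
choosing between two strategies by a hidden initial coin toss is equivalent to
a single strategy~\cite{Kuhn}.

Equation~\eqref{eq:g} gives $\ach\subseteq\bel(\ach)$. The converse follows by
making one move and continuing with suitable strategies from the successors.
By~\eqref{eq:shift}, $\bel(X)\subseteq\bel(\ach+c\one)\subseteq\ach+c\one$ for
all $c>0$, so $\bel(X)\subseteq X$. Each $\bel(X)_s$ is the downward closure of
a compact set. It is thus closed, and it contains $\ach_s$. Hence $\bel(X)=X$.

By the same one-move argument and induction, $L^k_s$ is the achievable set when
the payoff is the reward after $k$ moves. As rewards do not decrease,
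$L^k\subseteq L^{k+1}\subseteq\ach$.

For density, fix a strategy, and let $g^k(\omega)$ be its guarantee for the
reward $k$ moves after $\omega$. The increasing limit $g^\infty$
satisfies~\eqref{eq:g} and is at least the reward of the current node. Fix $i$,
and let Minimizer always choose a successor that minimizes $g^\infty_i$. Then
$g^\infty_i$ is a martingale. So the expected $i$-th reward at any time is at
most $g^\infty(s)_i$. Monotone convergence gives $g(s)\le g^\infty(s)$, and
hence $\bigcup_kL^k_s$ is dense in $\ach_s$.

Finally, a barrier contains $L^0$, hence every $L^k$, and hence $X$. \qed

\subsection{Proof of Lemma~\ref{lem:promise}}

Let $v_k$ be the promise after $k$ moves. Let $T$ be the first time at which
the promise is achievable from the current node. At time $T$, Maximizer
switches to a strategy that achieves it. Against any strategy of Minimizer, the
expected payoff is then at least $\mathbb E[v_T]$. We have
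$v_0\le\mathbb E[v_{\min(T,k)}]$ for all $k$. The promises are bounded above
and $T$ is almost surely finite, so Fatou's lemma gives
$v_0\le\mathbb E[v_T]$. \qed

\end{document}
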